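\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\cH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Prob}{\mathbf P}
\let\eps=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}{Claim}

\begin{document}

\title{Rainbow tight Hamilton cycles at the exact codegree threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k\ge3$ there is $c>0$ such that the following holds for large $n$. If an $n$-vertex $k$-uniform hypergraph with minimum codegree at least $(n-k+2)/2$ is edge-colored so that each color class has maximum codegree at most $cn$, then it has a properly colored tight Hamilton cycle. If, moreover, each color is used at most $cn^{k-1}$ times, then it has a rainbow one. The codegree bound is best possible even without colors. This removes the error term from a theorem of Antoniuk, Kam\v cev and Ruci\'nski and proves an exact form of their rainbow conjecture.
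\end{abstract}

\section{Introduction}

By Dirac's theorem, minimum degree $n/2$ forces a Hamilton cycle in a graph on $n\ge3$ vertices. The same degree is known to suffice when the edges are colored, with no color too frequent, and the cycle has to be properly colored or rainbow. We show that tight cycles in hypergraphs behave in the same way: the colors do not raise the codegree threshold at all.

A \emph{tight Hamilton cycle} in a $k$-uniform hypergraph (or \emph{$k$-graph}) $\cH$ is a cyclic ordering of its vertices in which any $k$ consecutive vertices form an edge. For a set $U$ of $k-1$ vertices let $N(U)=\{v:U\cup\{v\}\in\cH\}$ be the set of its \emph{neighbors}. The \emph{minimum} and \emph{maximum codegree}, $\delta_{k-1}(\cH)$ and $\Delta_{k-1}(\cH)$, are the smallest and the largest value of $|N(U)|$.

Katona and Kierstead~\cite{kk} constructed $n$-vertex $k$-graphs with $\delta_{k-1}=\lceil(n-k+2)/2\rceil-1$ and no tight Hamilton cycle, and conjectured that a larger codegree forces such a cycle. R\"odl, Ruci\'nski and Szemer\'edi proved this asymptotically for all $k$~\cite{rrs08}, and exactly for $k=3$ and large $n$~\cite{rrs11}. A proof for all $k$ and large $n$ was announced in 2026 by Letzter, Lang, Ranganathan and Sanhueza-Matamala (see~\cite{zhang}).

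Now let the edges of $\cH$ be colored, and let $\cH_i$ consist of the edges of color $i$. A subhypergraph is \emph{properly colored} if no two of its edges of the same color intersect, and \emph{rainbow} if no two of its edges have the same color. The two results for graphs mentioned above are due to Krivelevich, Lee and Sudakov~\cite{kls} and to Coulson and Perarnau~\cite{cp}. Complete hypergraphs were treated in~\cite{dfr,df,ksv}. Coulson, Keevash, Perarnau and Yepremyan~\cite{ckpy} suggested that, for suitably bounded colorings, every Dirac-type threshold is asymptotically equal to its rainbow version. They verified this for factors, and Kathapurkar, Morris and Perarnau~\cite{kmp} did so for loose Hamilton cycles. For tight cycles, the best result we know of is by Antoniuk, Kam\v cev and Ruci\'nski.

\begin{theorem}[\cite{akr}]\label{known}
Let $k\ge3$ and $\gamma>0$, let $c>0$ be sufficiently small and let $n$ be sufficiently large. Every colored $n$-vertex $k$-graph $\cH$ with $\delta_{k-1}(\cH)\ge(1/2+\gamma)n$ and $\Delta_{k-1}(\cH_i)\le cn$ for all $i$ has a properly colored tight Hamilton cycle.
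\end{theorem}

They asked whether one can take $\gamma=0$. They also conjectured that, for $\gamma>0$, the cycle can be made rainbow if in addition $|\cH_i|\le cn^{k-1}$ for all $i$. (The conclusion of Conjecture~1 in the preprint~\cite{akr} reads `properly colored', but the text around it shows that `rainbow' is meant.) We settle both problems, with the optimal codegree.

\begin{theorem}\label{main}
For each $k\ge3$ there are $c>0$ and $n_0$ with the following property. Let $\cH$ be a colored $k$-graph on $n\ge n_0$ vertices with
\[
\delta_{k-1}(\cH)\ge\frac{n-k+2}2\qquad\text{and}\qquad\Delta_{k-1}(\cH_i)\le cn\quad\text{for all }i.
\]
Then $\cH$ has a properly colored tight Hamilton cycle. If, in addition, $|\cH_i|\le cn^{k-1}$ for all $i$, then $\cH$ has a rainbow tight Hamilton cycle.
\end{theorem}

By the construction in~\cite{kk}, the codegree cannot be lowered. Both bounds on the coloring have the right order of magnitude, since codegrees are less than $n$ and a rainbow cycle needs $n$ colors.

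We prove a more general statement. A \emph{conflict system} on $\cH$ is a set of unordered pairs of distinct edges, said to be \emph{in conflict}. Let $\F(e)$ be the $k$-graph of all edges in conflict with $e$. The system is \emph{$c$-bounded} if, for every edge $e$, we have $\Delta_{k-1}(\F(e))\le cn$ and at most $cn^{k-1}$ edges of $\F(e)$ are disjoint from $e$.

\begin{theorem}\label{conflict}
For each $k\ge3$ there are $c>0$ and $n_0$ with the following property. Given a $k$-graph $\cH$ on $n\ge n_0$ vertices with $\delta_{k-1}(\cH)\ge(n-k+2)/2$ and a $c$-bounded conflict system on $\cH$, there is a tight Hamilton cycle in $\cH$ with no two edges in conflict.
\end{theorem}

Theorem~\ref{main} follows by taking as conflicts all intersecting pairs, respectively all pairs, of edges of the same color. With no conflicts, Theorem~\ref{conflict} is the announced result of Letzter, Lang, Ranganathan and Sanhueza-Matamala. Our proof relies neither on that result nor on Theorem~\ref{known}.

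To avoid conflicts we apply the lopsided local lemma to a random ordering of the vertices, as was done for complete hosts in~\cite{es,ls,bkp,ksv}. The ordering is not required to be a cycle of $\cH$. It only has to become one after a rearrangement inside blocks of bounded size. Such random blocks were used to construct spread measures in~\cite{kemp,jls}. Far from the extremal examples, we rearrange the blocks by the absorbing method of~\cite{rrs08}. Close to them, the cycle has to pass between different parts of $\cH$ along rare edges, like the bridges in~\cite{rrs11}. Our main tool there is Lemma~\ref{copy}, which turns walks that reuse a rare edge into paths. We work in an ultraproduct, in the spirit of Elek and Szegedy~\cite{elek}. This saves most of the bookkeeping of constants, but gives no explicit value of $c$.

Section~\ref{prelim} sets up the ultraproduct and the random ordering. The non-extremal and the extremal case of Theorem~\ref{conflict} occupy Sections~\ref{nonext} and~\ref{ext}.

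\section{Preliminaries}\label{prelim}

We write $Sxy$ for $S\cup\{x,y\}$ and $S-x$ for $S\setminus\{x\}$. For sequences, juxtaposition means concatenation. A \emph{walk} is a sequence of vertices in which any $k$ consecutive terms form an edge. A \emph{path} is a walk without repeated vertices, and its \emph{ends} are its first and last $(k-1)$-tuples. A \emph{chain} is a sequence of ordered edges, each differing from the previous one in at most one coordinate. Note that the concatenation of a chain is a walk. The \emph{components} of a $k$-graph are the components of the containment graph between its $(k-1)$-sets and its edges.

\medskip
Suppose that Theorem~\ref{conflict} fails for some $k$. For each $m$ take a counterexample with $c=1/m$ and at least $m$ vertices, and form the ultraproduct along a non-principal ultrafilter. From now on $\cH$ is this ultraproduct and $V$ is its vertex set. Thus $n=|V|$ is an infinite hyperinteger, $\delta_{k-1}(\cH)\ge(n-k+2)/2$, and the conflict system is $c$-bounded for an infinitesimal $c$. Ultraproducts of sets and functions are called \emph{internal}. By \L o\'s's theorem, results of finite combinatorics apply to internal objects, and we reach a contradiction once we find an internal conflict-free tight Hamilton cycle in $\cH$. The word `finite' keeps its ordinary meaning, $o(1)$ denotes an infinitesimal, and $O(1)$ denotes a number bounded by an ordinary real.

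We use the standard \emph{saturation} property: an internal set covered by countably many internal sets is covered by finitely many of them. The \emph{measure} of an internal set $D\subset V^m$ is the real number infinitesimally close to $|D|/n^m$. It extends to a countably additive measure, the Loeb measure (see~\cite{elek}), to which the words \emph{null} and \emph{almost all} refer. A family of $m$-sets is measured by the set of their orderings, and a family of edges $e$ containing a fixed set $Y$ is measured by the sets $e\setminus Y$. We write $C\approx D$ if $C\triangle D$ is null. Every set $N(U)$ has measure at least $1/2$.

A \emph{half} is an internal set $C\subset V$ of measure $1/2$. For $0\le j\le k$, \emph{layer $j$} of $C$ consists of all $k$-sets with exactly $j$ vertices in $C$. A layer is \emph{empty} if almost none of its members are edges, and \emph{full} if almost all are.

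\begin{prop}\label{layers}
A layer next to an empty layer is full. If two halves $C$ and $C'$ both have an empty layer, then $C'\approx C$ or $C'\approx V\setminus C$.
\end{prop}

\begin{proof}
Let layer $j$ of $C$ be empty. For almost every $(k-1)$-set $U$ with $j$ vertices in $C$, the set $N(U)\setminus C$ is null, so $N(U)\approx C$. Hence layer $j+1$ is full, and symmetrically so is layer $j-1$. If the second assertion fails, then $C$ and $C'$ cut $V$ into four sets of positive measure. Every layer of $C$ then meets every layer of $C'$ in positive measure, which is impossible for a full and an empty layer.
\end{proof}

Fix a half $A$, choosing one with an empty layer if possible, and let $B=V\setminus A$. We call $A$ and $B$ the \emph{sides}. The \emph{type} of a set or tuple is the number of its vertices in $A$. Unless stated otherwise, layers are those of $A$. We say that $\cH$ is \emph{extremal} if some layer $j$ with $|j-k/2|\le1$ is empty.

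\medskip
Next we introduce countable samples of $V$ in which `almost all' becomes `all'. Let $F\subset V$ be finite. A set of tuples $(v_1,\dots,v_m)$ is \emph{definable over $F$} if it is given by a Boolean combination of conditions of two kinds: that $v_i\in A$, and that $k$ specified vertices among $v_1,\dots,v_m$ and the elements of $F$ form an edge. For a finite set $X$, a countably infinite set $R\subset V\setminus X$ is \emph{generic over $X$} if, for every finite $F\subset X\cup R$ and every $D$ definable over $F$,
\[
D\text{ has positive measure}\iff D\text{ contains a tuple of distinct vertices of }R\setminus F.
\]
Such a set is also generic over every subset of $X$, and it stays generic when finitely many vertices are removed. When $X=\emptyset$ we just say \emph{generic}. The following consequences will be used without comment. The set $R$ contains no edge of an empty layer and no non-edge of a full layer. Every $(k-1)$-set $U\subset X\cup R$ has infinitely many neighbors in $R$. If none of them lies in $B$, then $N(U)\approx A$ and all vertices of $(A\cap R)\setminus U$ are neighbors of $U$; the same holds with the sides exchanged.

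\begin{prop}\label{generic}
Let $X\subset V$ be finite.
\begin{enumerate}[(a)]
\item There is a set generic over $X$. It can be chosen to contain a tuple from any given set of positive measure.
\item Let $R$ be generic over $X$, let $F\subset R$ be finite and let $t$ be a finite positive integer. Then there are disjoint $t$-sets $K_v\subset R$, $v\in F$, with $K_v$ on the side of $v$, such that every edge of $\cH[X\cup F]$ remains an edge when each of its vertices $v\in F$ is replaced by any member of $K_v$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose $(r_1,\dots,r_n)\in V^n$ according to the Loeb measure and let $R$ consist of the $r_i$ with finite $i$. Almost surely these are distinct and lie outside $X$. Fix the Boolean combination defining $D$, and fix which elements of $X$ and which indices make up $F$. There are countably many such choices. Let $q$ be finite. The probability that $D$ has density below $1/q$ and contains the tuple at $m$ given other indices is at most $1/q$. The probability that $D$ has density at least $1/q$ and misses the tuples at $t$ disjoint $m$-tuples of other indices is at most $(1-1/q)^t$. As $q$ and $t$ are arbitrary, $R$ is almost surely generic over $X$. This gives both assertions.

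(b) Start with $K_v=\{v\}$ and add vertices one at a time. Let $F'$ consist of $X$ and all vertices used so far. The set of vertices which lie on the side of $v$ and in exactly the same sets $N(U)$, $U\subset F'-v$, as $v$ is definable over $F'-v$. It contains $v$, so it has positive measure, and so it contains a vertex of $R\setminus F'$. Adding this vertex to $K_v$ preserves the required property.
\end{proof}

Our last tool deals with the conflicts. Divide the set $\Z_n$ of \emph{positions} into intervals, called \emph{blocks}, of lengths between $k$ and $s$, where $s\ge48$ is finite. A \emph{zone} is a union of two consecutive blocks. Let $o(n)$ positions be \emph{pinned} to distinct vertices, and call all other positions and vertices \emph{free}. We assume that every zone has a free position and that only finitely many zones have more than one pinned position. Divide the free positions, and likewise the free vertices, into one or two classes, so that corresponding classes have the same size, at least $n/3$. All these choices are internal. Let $\pi:\Z_n\to V$ be a uniformly random bijection which respects the pins and the classes. Given finitely many values of $\pi$, its values at finitely many other free positions are independent and uniform in their classes, up to $o(1)$ in total variation.

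\begin{prop}[Random ordering]\label{order}
For each zone $J$ let $E_J$ be an event determined by $\pi|_J$, the family of these events being internal. Suppose that $\Prob(E_J\mid\pi(p)=v)\le s^{-2}$ for every free $p\in J$ and every $v$ in the class of $p$. Then there is an outcome $\pi$ for which no $E_J$ occurs and the following holds: if two edges in conflict each lie in the image of a zone, then they have the same set of free vertices.
\end{prop}

\begin{proof}
We use the lopsided local lemma~\cite{es} in the following form (see~\cite[Section~2.2]{kmp}). Take a graph on a family of events. Suppose that the probability of an event does not increase when we condition on the failure of any set of its non-neighbors, and that the probabilities in every closed neighborhood sum to at most $1/4$. Then with positive probability no event occurs.

An \emph{elementary} event has the form $\pi|_Y=\alpha$ for a set $Y$ of free positions. It \emph{involves} the positions in $Y$ and the vertices in $\alpha(Y)$. Join two elementary events if they involve a common position or vertex. The first hypothesis of the local lemma follows by a well-known argument (cf.~\cite{ls}). Given another possible value $\alpha'$ of $\pi|_Y$, take a class-preserving permutation $\theta$ of $\alpha(Y)\cup\alpha'(Y)$ with $\theta\alpha=\alpha'$. If $\pi|_Y=\alpha$, then under $\theta\pi$ each position outside $Y$ either keeps its vertex or receives one from $\alpha(Y)$, so no new non-neighbor of our event occurs. Hence, given the failure of some non-neighbors, $\alpha$ is a least likely value of $\pi|_Y$.

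Let $K,K'$ be $k$-sets of positions, each inside a zone, with different sets of free positions. Let $E_{K,K'}$ be the event that $\pi(K)$ and $\pi(K')$ are edges in conflict. Split each $E_J$ and each $E_{K,K'}$ into elementary events by specifying $\pi$ on all free positions of $J$, respectively of $K\cup K'$. The \emph{load} of a position or vertex is the total probability of those of these events which involve it. An event involves at most $2s$ positions and $2s$ vertices, so it suffices to bound all loads by $3s^{-2}$.

The numbers $\Prob(\pi(p)=v)$ form a doubly stochastic matrix. So a bound on the expected number of occurring events that involve $p$, given $\pi(p)=v$, which is valid for all $p$ and $v$, is also a bound on their contribution to every load. In particular, the events $E_J$ contribute at most $2s^{-2}$.

Now consider triples $(p,K,K')$ with $p\in K$ free. If $q\in K\triangle K'$ is free, then the codegree bound on conflicts shows that $E_{K,K'}$ has probability $O(c)$, whatever the values of $\pi$ on $(K\cup K')-q$ are. Call the triple \emph{degenerate} if $p$ is the only free position of $K\triangle K'$.

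Fix $p$, condition on $\pi(p)=v$, and sum over the non-degenerate triples. There are $O(1)$ choices of $K$. There are $O(1)$ sets $K'$ which meet $K$ or have at least two pinned positions, and they contribute $O(c)$. For the remaining $K'$, condition also on $\pi(K)=e$ and consider the at most $cn^{k-1}$ edges $f\in\F(e)$ disjoint from $e$. If $f$ has no pinned vertex, then it can be the image of $O(n)$ sets $K'$, each time with probability $O(n^{-k})$. If it has one, then it can be the image of $O(1)$ sets $K'$, each time with probability $O(n^{1-k})$. The total is $O(c)$.

In a degenerate triple, $K'\setminus K$ is non-empty and pinned, and if $K\cap K'=\emptyset$ then $K-p$ is pinned too. Hence every $p$ is in $O(1)$ degenerate triples, and only $o(n)$ positions $p$ are in any. These triples add $O(c)$ to the load of a position and $o(n)\cdot O(1/n)$ to the load of a vertex. Thus all loads are at most $2s^{-2}+o(1)$.
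\end{proof}

\section{Hamilton cycles in the non-extremal case}\label{nonext}

In this section $\cH$ is not extremal. Let $[i_1,i_2]$ be the maximal interval of non-empty layers which contains all $j$ with $|j-k/2|\le1$. Then $i_1\le(k-1)/2$ and $i_2\ge(k+1)/2$. By Proposition~\ref{layers}, layer $i_1$ is full if $i_1>0$, and layer $i_2$ is full if $i_2<k$. An edge is \emph{central} if its type lies in $[i_1,i_2]$. A set or tuple of $k-1$ distinct vertices is \emph{central} if its type lies in $[i_1-1,i_2]$. All $(k-1)$-subsets of a central edge are central. Conversely, inside a generic set, every edge containing a central $(k-1)$-set is central.

A $(k-1)$-tuple $\tau$ is \emph{connectable} if $\tau\sigma$ is a walk for at least $2^{-k}n^{k-1}$ central tuples $\sigma$, and the same is true of $\sigma\tau$. A \emph{connector} from $\tau$ to $\tau'$ is a sequence $\sigma$ such that $\tau\sigma\tau'$ is a walk. We derive the theorem from three lemmas, which are proved afterwards.

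\begin{lemma}[Connecting Lemma]\label{con}
Almost all central tuples are connectable. There is a finite $L$ such that, for all connectable $\tau,\tau'$ and all $r\in\Z_k$, there are at least $n^m/L$ connectors of length $m$ from $\tau$ to $\tau'$, for some $m\le L$ with $m\equiv r\pmod k$.
\end{lemma}

An \emph{absorber} for a $k$-set $X$ is a path $P$, disjoint from $X$ and with connectable ends, such that $V(P)\cup X$ spans a path with the same ends.

\begin{lemma}[Absorbing Lemma]\label{abs}
There is a finite $L$ such that every $k$-set has at least $n^m/L$ absorbers on $m$ vertices, for some $m\le L$.
\end{lemma}

A set of vertices is \emph{tidy} if it contains no edge of an empty layer and no non-edge of a full layer.

\begin{lemma}[Covering Lemma]\label{cov}
For every finite $t$ there is a finite $C_t$ such that the following holds. Let $U$ be a finite tidy set with $\delta_{k-1}(\cH[U])\ge0.4|U|$ and $\big||U\cap A|-|U|/2\big|\le|U|/(4k)$. Then all but at most $C_t$ vertices of $U$ can be partitioned into paths on $kt$ vertices, all of whose edges are central.
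\end{lemma}

\begin{proof}[Proof of Theorem~\ref{conflict} in the non-extremal case]
Let $L$ serve for Lemmas~\ref{con} and~\ref{abs}, let $\eps=1/(100k)$, and choose ordinary positive constants
\[
1/s\ll1/t\ll\gamma_3\ll\gamma_2\ll\gamma_1\ll\eps/L .
\]
We apply Proposition~\ref{order} with one class, no pins, and blocks of lengths between $s/2$ and $s$. In each block fix disjoint $L$-tuples of positions, called \emph{slots}, with $\lceil\gamma_is\rceil$ slots of \emph{kind $i$} for $i=1,2,3$. Identify blocks and slots with their images under $\pi$. If the zone $J$ consists of a block $W$ and the next block $W'$, let $E_J$ be the event that one of the following fails.
\begin{enumerate}[(i)]
\item $\delta_{k-1}(\cH[W])\ge0.45|W|$ and $\big||W\cap A|-|W|/2\big|\le\eps|W|$.
\item For all connectable $\tau,\tau'$ in $W\cup W'$, all $r\in\Z_k$ and $i\in\{1,3\}$, at least $\gamma_is/(2L)$ slots of kind $i$ in $W$ begin with a connector from $\tau$ to $\tau'$ of length $r$ modulo $k$.
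\item For every $k$-set $X\subset W$, at least $\gamma_2s/(2L)$ slots of kind 2 in $W$ begin with an absorber for~$X$.
\item For some $v\in W$, the set $W-v$ is tidy and all its central tuples are connectable.
\end{enumerate}
Condition on one value of $\pi$. Then (iv) fails with probability $o(1)$. For (i)--(iii), fix also the positions and the values of the at most $2k-2$ vertices in question, apply Chernoff's bound to the remaining positions or slots, and take a union bound. The probability of failure is at most $s^{3k}e^{-\beta s}+o(1)$, where $\beta>0$ does not depend on $s$. So Proposition~\ref{order} applies, and we fix the ordering it gives.

By (i) and (iv), every block $W$ contains a connectable tuple $\tau_W$. We shall find a path from $\tau_W$ to $\tau_{W'}$ on the vertex set $W\cup\tau_{W'}$. Together these paths form a tight Hamilton cycle. Each of its edges lies in a zone, so it is conflict-free.

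Discard the fewer than $k$ slots which meet $\tau_W$. From each slot of kind 2 which begins with an absorber, take the longest such initial segment. Join $\tau_W$ and all these segments into one path $P$ starting with $\tau_W$, using connectors from distinct slots of kind 1. This is possible by (ii), as $\gamma_2\ll\gamma_1$.

Let $U$ consist of the vertices of $W-v$ lying neither on $P$ nor in a remaining slot of kind 3. Since $|W\setminus U|\le\eps|W|$, Lemma~\ref{cov} applies to $U$. It gives at most $s/t$ paths, whose ends are connectable by (iv). Append them to $P$ one by one, and finally append $\tau_{W'}$, using connectors from distinct slots of kind 3. Choose the length of the last connector so that the number of unused vertices of $W$ is divisible by $k$. This number is at most $L\lceil\gamma_3s\rceil+C_t+1<\gamma_2s/(4L)$. Split the unused vertices into $k$-sets. By (iii) they have disjoint absorbers on $P$, and absorbing them completes the path.
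\end{proof}

\subsection{Connecting Lemma}

Throughout this subsection $R$ is generic, and components are those of $\cH[R]$. We first show that only an empty layer can separate two components.

\begin{claim}\label{split}
Let $S\subset R$ be a $(k-2)$-set and let $u,v\in R\setminus S$. If $Su$ and $Sv$ lie in different components, then $u$ and $v$ lie on different sides and layer $|S\cap A|+1$ is empty.
\end{claim}

\begin{proof}
The sets $Su$ and $Sv$ have no common neighbor in $R$. So their neighborhoods are complementary halves, up to null sets, and the same holds for any such pair.

Let $C\approx N(Su)$ be definable over a finite set $F\subset R$. Put $D=V\setminus C$ and $R'=R\setminus F$. Call a $(k-2)$-set $S'\subset R$ \emph{split} if there are $u',v'\in R\setminus S'$ such that $S'u'$ and $S'v'$ lie in different components, $N(S'u')\approx C$ and $N(S'v')\approx D$. In that case, by genericity, for $y\in R'\setminus S'$ the set $S'y$ lies in the component of $S'u'$ if $y\in C$, and in that of $S'v'$ if $y\in D$. Accordingly $N(S'y)\approx C$ or $N(S'y)\approx D$. Hence, for distinct $y,z\in R'\setminus S'$,
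\begin{equation}\label{cliques}
S'yz\in\cH\iff y,z\in C\ \text{ or }\ y,z\in D.
\end{equation}

Let $S'=Tx$ be split, and let $y\in C$ and $z\in D$ belong to $R'\setminus S'$. We show that $Ty$ or $Tz$ is split. By~\eqref{cliques}, all sets $Tyy'$ with $y'\in(C\cap R')\setminus S'y$ lie in the component of $S'y$, and all analogous sets $Tzz'$ lie in the component of $S'z$. The set $Tyz$ lies outside one of these two components, say the first. Then no such $y'$ is a neighbor of $Tyz$. So $N(Tyz)\approx D$ and $N(Tyy')\approx C$, and $Ty$ is split.

Replacing the vertices of $S$ one by one, we obtain a split set inside $R'$. If $S'=Tx\subset R'$ is split and $x\in C$, then $Tz$ is not split, for otherwise~\eqref{cliques} would make $Txyz$ both an edge and a non-edge. Thus $x$ can be replaced by any $y\in(C\cap R')\setminus S'$, and symmetrically if $x\in D$. Consequently, all $(k-2)$-subsets of $R'$ with $|S'\cap C|$ vertices in $C$ are split. By~\eqref{cliques}, layer $|S'\cap C|+1$ of $C$ has no edge inside $R'$, so it is empty.

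Apply this first with $C=N(Su)$ and $F=Su$. We find that $N(Su)$ has an empty layer. By the choice of $A$ and Proposition~\ref{layers}, we may assume that $N(Su)\approx A$, after exchanging $u$ and $v$ if necessary. Now the same argument with $C=A$, $F=\emptyset$ and $S'=S$ gives the claim.
\end{proof}

Any two central $(k-1)$-subsets of $R$ are linked by a sequence of central sets, obtained by replacing one vertex at a time. If two consecutive sets have types $j-1$ and $j$, then $j\in[i_1,i_2]$. So by Claim~\ref{split} the central sets and edges of $\cH[R]$ form a single component. Next we take care of the orderings; for related arguments see~\cite{sankar,zhang}.

\begin{claim}\label{walks}
Any two central tuples of $R$ have connectors inside $R$ of every length modulo $k$.
\end{claim}

\begin{proof}
Call two vertices $x,y$ of a central edge $e\subset R$ \emph{swappable} if $N(e-x)\cap N(e-y)$ has positive measure. Given $z\in R$ in this intersection, the steps $(x,y),(z,y),(z,x),(y,x)$ form a chain which exchanges $x$ and $y$ in any ordering of $e$.

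Suppose that in every central edge $e\subset R$ the graph of swappable pairs is disconnected. Then for each $e$ there is a half $C$ such that every set $N(e-x)$ equals $C$ or $V\setminus C$, up to a null set. As the central edges form one component, the same $C$ serves for all of them. If $[i_1,i_2]\ne[0,k]$, then the central sets of type $i_1-1$ or $i_2$ show that we may take $C=A$. Otherwise take $C=N(U)$ for some $U\subset R$. Remove from $R$ the finite set over which $C$ is defined, and call the resulting generic set $R'$. If $Ty$ and $Tz$ are central edges in $R'$, then $y$ and $z$ both lie in $C$ or both lie outside it. The central edges of $\cH[R']$ also form one component, so they all have the same number of vertices in $C$. In the first case this contradicts $i_1<i_2$. In the second case all edges are central, and $R'$ contains an edge with at most one vertex in $C$ and an edge with at least $k-1\ge2$, which is again a contradiction.

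So for some central edge the graph is connected, and all its orderings are joined by chains. It follows that any two ordered central edges of $\cH[R]$ are joined by a chain. Given central tuples $\tau,\tau'$, extend them to ordered edges $\tau y$ and $\tau'y'$ in $R$. Take a chain from $\tau y$ to a cyclic shift of $\tau'y'$, and continue periodically until the walk ends with a further copy of $\tau'$. The $k$ shifts give all $k$ residues.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{con}]
Let $\tau$ be a central tuple in a generic set $R$. The $(k-1)$-tuples $\sigma$ for which $\tau\sigma$ is a walk have measure at least $2^{1-k}$. All of them that lie in $R$ are central, so almost all are central. The same holds for $\sigma\tau$, so $\tau$ is connectable. The first assertion now follows from Proposition~\ref{generic}(a).

Let $\tau,\tau'$ be any connectable tuples and let $R$ be generic over $\tau\cup\tau'$. There are central tuples $\sigma,\sigma'$ in $R$ such that $\tau\sigma$ and $\sigma'\tau'$ are walks. By Claim~\ref{walks} there is a connector from $\tau$ to $\tau'$ inside $R$, of some length $m\equiv r$. By Proposition~\ref{generic}(b) we can make its vertices distinct. Hence the connectors of length $m$ have positive measure. So every triple $(\tau,\tau',r)$ is served by some finite $L$, and by saturation one $L$ serves them all.
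\end{proof}

\subsection{Absorbers}

The absorbers come from a lattice argument of the kind familiar from hypergraph matchings~\cite{km}.

\begin{proof}[Proof of Lemma~\ref{abs}]
Let $X=\{x_1,\dots,x_k\}$ and let $R$ be generic over $X$. Take a $(k-2)$-set $S\subset R$ of type $i_1$. Adding to $S$ a neighbor of $Sx_p$ in $R$, we get a central tuple $\tau_p$ which forms an edge with $x_p$. By Claim~\ref{walks} there is a walk $Q$ in $R$ from $\tau_1$ to $\tau_k$ which contains $\tau_1,\dots,\tau_k$, starting at places with distinct residues modulo $k$.

Let $\Lambda\subset\Z^R$ be the group generated by the indicator vectors of the edges of $Q$. Two terms of $Q$ at distance $k$ have the same indicator vector modulo $\Lambda$. The tuples $\tau_p$ together cover each residue exactly $k-1$ times, so $\sum_p\mathbf 1_{\tau_p}$ is congruent to $k-1$ times the vector of the first edge, and hence lies in $\Lambda$. Therefore there are multisets $M,M'$ of edges of $Q$ with
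\[
\sum_{e\in M}\mathbf 1_e=\sum_{e\in M'}\mathbf 1_e+\sum_{p=1}^k\mathbf 1_{\tau_p}.
\]
In a walk we may replace a segment $e$ of length $k$ by $ee$, or the segment $\tau_p$ by $\tau_px_p\tau_p$. The result is a walk with the same ends, which still contains all old segments of length at most $k$. Obtain $P$ from $Q$ by doubling the edges in $M$. Obtain $P'$ from $Q$ by doubling the edges in $M'$ and inserting each $x_p$ once. Every vertex of $R$ occurs equally often in $P$ and in $P'$.

By Proposition~\ref{generic}(b) we can replace these occurrences by distinct vertices, using the same vertices in both walks and keeping the ends equal. Then $P$ and $P'$ are paths with the same central ends, and $V(P')=V(P)\cup X$. By genericity, the tuples which can play the role of $P$ have positive measure, and almost all of them have connectable ends. Saturation gives one $L$ for all $X$.
\end{proof}

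\subsection{Covering by long paths}

We use a special case of a theorem of Mycroft~\cite[Theorem~1.5]{mycroft}. Let $K$ be the complete $k$-partite $k$-graph with parts of size $t$, and let $\alpha>0$. Then there is a constant $C$ such that every sufficiently large $k$-graph on $m$ vertices with minimum codegree at least $(1/k+\alpha)m$ has disjoint copies of $K$ covering all but at most $C$ vertices.

\begin{proof}[Proof of Lemma~\ref{cov}]
We may assume that $U$ is large. If layer $i$ is full, then any $it$ vertices of $U\cap A$ and $(k-i)t$ vertices of $U\cap B$ span a path with all edges of type $i$. Suppose first that $i_1>0$ and $i_2<k$. The equations $kt(x+y)=|U|$ and $t(i_1x+i_2y)=|U\cap A|$ have a non-negative solution, and we take $\lfloor x\rfloor$ paths in layer $i_1$ and $\lfloor y\rfloor$ paths in layer $i_2$.

So by symmetry let $i_2=k$. Since $K$ has a spanning path, Mycroft's theorem partitions all but a bounded number of vertices of $U$ into paths on $kt$ vertices. If $i_1=0$, we are done. Otherwise $U$ has no edge of type $i_1-1$, so the edges of each path are either all central or all of type less than $i_1$. Put $f(Y)=|Y\cap A|-i_1|Y|/k$. Then $0\le f\le kt$ on the central paths, $f<0$ on the others, and $f(U)\ge|U|/(4k)$. Let $Y$ be the union of the non-central paths, and add central paths to it until $0\le f(Y)\le kt$. As $k-i_1\ge k/2$, all but at most $2kt$ vertices of $Y$ can now be partitioned into paths in the full layer $i_1$.
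\end{proof}

\section{Hamilton cycles in the extremal case}\label{ext}

Now let $\cH$ be extremal. After exchanging the sides if necessary, there is an integer $h$ with
\[
k/2\le h\le k/2+1,\qquad 2\le h\le k-1,
\]
such that layer $h-1$ is empty. Layers $h$ and $h-2$ are then full.

We first adjust the sides. The \emph{link} of a vertex $x$ consists of the sets $e-x$ with $x\in e\in\cH$. Extending $Sx$ to an edge, for $(k-2)$-sets $S$ of type $h-1$, we see that in the link of $x$ the sets of type $h-1$ or the sets of type $h$ have measure at least $2^{-k}$. Move $x$ to the other side if fewer than $2^{-k-1}n^{k-1}$ tuples form with $x$ an edge of type $h$. As layer $h$ is full, only $o(n)$ vertices move. So empty and full layers remain such, and from now on
\begin{equation}\label{every}
\text{every vertex lies in a positive measure of edges of type }h.
\end{equation}

We shall plan the cycle as a word in the letters $A$ and $B$. A \emph{row} is a word of length $k$, and its \emph{pattern} is the set $P\subset\Z_k$ of places with the letter $A$. The \emph{surplus} of a word made of $m$ rows is the number of its letters $A$ minus $hm$. A sequence of vertices spells a word, so these terms apply to walks too.

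Let $P,P'$ be patterns such that layers $|P|$ and $|P'|$ are full. A \emph{gadget} from $P$ to $P'$ is a word made of finitely many rows, the first with pattern $P$ and the last with pattern $P'$, in which some places are pinned to distinct vertices of the indicated sides. We require the following.
\begin{enumerate}[(G1)]
\item The first and the last row have no pins, and no two pins are at distance exactly $k$.
\item The \emph{fillings}, that is, the ways to put vertices of the indicated sides on the unpinned places so as to get a path, have positive measure.
\item No two \emph{pinned edges}, that is, edges formed by $k$ consecutive pins, are in conflict.
\end{enumerate}
A gadget is \emph{clear of} a set $Z\subset V$ if it pins no vertex of $Z$ and none of its pinned edges is in conflict with an edge inside $Z$. Two gadgets are \emph{compatible} if they pin disjoint sets of vertices and there is no conflict between their pinned edges. A \emph{route} is an internal concatenation of pairwise compatible gadgets, each ending in the pattern with which the next begins. Any number of \emph{plain} (unpinned) rows of that pattern may stand between them.

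Let $j\in\{h-1,h+1\}$ be an empty layer with $j\le k-1$. A \emph{$j$-switch} is a gadget, in either direction, between patterns $P\subset P'$ of sizes $j-1$ and $j+1$. A vertex $x$ is \emph{$j$-flexible} if $Sxa,Sxb\in\cH$ for a positive measure of triples $(S,a,b)$, where $S$ is a $(k-2)$-set of type $j-1$, $a\in A$ and $b\in B$. The exact value of the codegree is needed only in the next two lemmas.

\begin{lemma}[Switching Lemma]\label{switch}
Prescribe the two patterns of a $j$-switch, its direction, and the parity of its surplus.
\begin{enumerate}[(a)]
\item Every $j$-flexible vertex is the only pinned vertex of such a switch.
\item If at most one vertex is $j$-flexible, then for every finite $Z$ there is such a switch clear of $Z$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Balancing Lemma]\label{balance}
Suppose that $h=k/2$, that layer $h+1$ is also empty, and that at most three vertices are $(h-1)$-flexible or $(h+1)$-flexible. Let $P$ be a pattern of size $h$. Then there is $w_0\ne0$ such that for every finite $Z$ there is a gadget from $P$ to $P$ with surplus $w_0$ which is clear of $Z$.
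\end{lemma}

These two lemmas will yield the third, which is the one we apply.

\begin{lemma}[Route Lemma]\label{route}
Let $P_0,P_1$ be patterns of size $h$ with $|P_0\setminus P_1|\le1$, and let $w=(1/2-h/k)n+o(n)$ be a hyperinteger. Then there is a route from $P_0$ to $P_1$ with surplus $w$ and at most $n/2+o(n)$ letters. It has $o(n)$ gadgets, taken from a finite list, and each of them has a pattern of size $h$ at one or both ends.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{conflict} in the extremal case]
Write $n=qk+r$ with $0\le r<k$. List the cosets of the subgroup of $\Z_k$ generated by $r$ one after another, each in the order $p,p+r,p+2r,\dots$. Let $P_0$ consist of the first $h$ elements of the list and let $P_1=P_0+r$. Then $|P_0\setminus P_1|\le1$. Let $r_A$ be the number of letters $A$ among the first $r$ letters of the row with pattern $P_1$. Take the route given by Lemma~\ref{route} for $w=|A|-hq-r_A$. Being compatible, only finitely many of its gadgets have pins.

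By Markov's inequality there is an internal set of $o(n)$ \emph{exceptional} vertices such that every other vertex lies in $o(n^{k-1})$ non-edges of full layers. Let $x$ be an exceptional vertex not pinned by the route, and let $R$ be generic over $\{x\}$. By~\eqref{every} there is an edge $e\ni x$ of type $h$ with $e-x\subset R$. Order it with pattern $P_0$, and obtain $e'$ by replacing $x$ with a new vertex of $R$ on the same side. By Proposition~\ref{generic}(b), the walk $e'ee'$ gives a gadget from $P_0$ to $P_0$ with surplus $0$ which pins only $x$. Put one such gadget for each $x$ in front of the route. By saturation there is a finite $L$ such that these gadgets can be chosen internally, and every gadget has at most $L$ letters and fillings of measure at least $1/L$.

Let $M$ be finite and large, and let $s=L+kM$. Extend each gadget by $M$ plain rows at an end whose pattern has size $h$. The gadget and these rows form a block. Add further plain rows of patterns $P_0$ and $P_1$ until there are $q$ rows. Do this so that there is such a row on both sides of every block built for an exceptional vertex, and one at the very end. Each row outside the blocks defined so far is a block by itself. Finally, append to the last block the first $r$ letters of the row with pattern $P_1$.

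We have a word of length $n$ with exactly $|A|$ letters $A$, and we read it cyclically. As $P_1=P_0+n$, any $k$ consecutive positions either lie in one gadget, or are free and spell a word whose type is that of a full layer.

Apply Proposition~\ref{order} with the two classes given by the sides. Let $E_J$ be the event that some $k$ free vertices of $\pi(J)$ form a non-edge of a full layer, or that the first block of $J$ has a gadget with no filling among the free vertices of that block. Condition on $\pi(p)=v$. Since $v$ is not exceptional, the first alternative has probability $o(1)$. The $M$ added rows contain at least $M$ letters of each kind, so they provide $\lfloor M/L\rfloor-1$ disjoint attempts at a filling which avoid $p$. Hence
\[
\Prob(E_J\mid\pi(p)=v)\le(1-1/L)^{\lfloor M/L\rfloor-1}+o(1)\le s^{-2}.
\]

Take the resulting ordering. Inside each block with a gadget, permute the free vertices of each side so that the gadget receives a filling. Now any $k$ consecutive vertices form an edge, which lies in the image of a zone. Suppose that two edges of this Hamilton cycle are in conflict. Then they have the same free vertices. If they are disjoint, both are pinned edges, contrary to (G3) or to compatibility. If they intersect, they start at positions $p$ and $p+i$ with $0<i<k$. Then $p$ and $p+k$ lie in their symmetric difference and so are both pinned, contrary to (G1).
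\end{proof}

\subsection{From walks to gadgets}

A set $X$ of at most $k$ vertices is \emph{clear of} $Z$ if $X\cap Z=\emptyset$ and $X$ is not an edge in conflict with an edge inside $Z$. A family of such sets is \emph{abundant} if for every countable $Z$ it has a member clear of $Z$. If an abundant family is divided into countably many parts, then one part is abundant. Since each edge is in conflict with only $o(n^{k-1})$ edges disjoint from it, for countable $Z$ and almost every $(k-1)$-set $T$,
\begin{equation}\label{clear}
T\cap Z=\emptyset\text{, and every edge }Ty\text{ with }y\notin Z\text{ is clear of }Z.
\end{equation}

The point of the next lemma is that the walks in it may use the vertices of $X$ many times.

\begin{lemma}\label{copy}
Let $\cX$ be abundant and let $P,P'$ be patterns of full layers. Suppose that for every $X\in\cX$ there are a set $R$ generic over $X$ and a walk $Q_X$ in $\cH[X\cup R]$, made of finitely many rows, whose first and last rows lie in $R$ and have patterns $P$ and $P'$. Suppose that the surpluses of these walks are all even, or all odd, or all non-zero. Then there is an integer $w_0$ with the same property such that, for every finite $Z$, some gadget from $P$ to $P'$ with surplus $w_0$ is clear of $Z$.
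\end{lemma}

\begin{proof}
Fix $X$ and $R$, and call the terms from $X$ \emph{special}. A sequence is \emph{sparse} if its special terms can be grouped into \emph{clusters}, each lying within $k$ consecutive places, with at least $k$ terms from $R$ between consecutive clusters. Let $\tau$ be a tuple of $k-1$ distinct vertices of $X\cup R$. A \emph{detour} for $\tau$ is a sparse sequence $\rho$ in $X\cup R$, of length $1$ modulo $k$, which begins and ends with $k$ terms from $R$ and makes $\tau\rho\tau$ a walk. Suppose that a term $x$ of a walk is preceded by the $(k-1)$-tuple $\sigma$, and that $\rho$ is a detour for $\sigma$. To \emph{insert a detour before $x$} is to insert $\rho\sigma$ there. This gives a walk, and does not change the $k-1$ terms preceding any old term.

We show that every $\tau$ has a detour, by induction on the number of its special terms. Take $y\in N(\tau)\cap R$. If there are no special terms, then $y\tau y$ is a detour. Otherwise consider the walk $\tau y\tau$. Each special term $x$ of the second $\tau$ is preceded by an ordering $\sigma$ of $(\tau\cup\{y\})-x$, which has fewer special terms. Insert a detour before each such $x$. Only terms from $R$ stand between the first $\tau$ and the first detour. Each detour is followed by $\sigma x$ and then by terms from $R$, up to the next detour or the end. The walk still ends with $\tau$, and this $\tau$ contains all special terms after the last detour. So deleting the first and the last $\tau$ leaves a detour for $\tau$.

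Now insert a detour $t\ge1$ times before every special term of $Q_X$. The result is a sparse walk made of rows, with the same first and last row. Its surplus is $w+tw'$, where $w$ is the surplus of $Q_X$ and $w'$ is an integer independent of $t$. For $t=2$ it has the parity of $w$, and if $w\ne0$ then it is non-zero for $t=1$ or $t=2$. We may therefore assume that every $Q_X$ is sparse.

Number the vertices of $X$, and number the distinct vertices of $R$ on $Q_X$; say there are $m$ of the latter. The \emph{shape} of $Q_X$ records, for each term, whether it is special, its number and its side. Let $\Omega_X\subset V^m$ consist of the tuples which, when substituted for these $m$ vertices, give a walk spelling the same word. By genericity $\Omega_X$ has positive measure. Passing to an abundant subfamily, we may assume that all walks have the same shape and that all $\Omega_X$ have measure at least some real $\eta>0$. Let this shape have surplus $w_0$ and $\ell$ clusters.

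Given $Z$, choose more than $\ell/\eta$ members of $\cX$, each clear of the union of $Z$ and the earlier ones. By averaging, for some $\ell$ of them, say $X_1,\dots,X_\ell$, the set $\bigcap_i\Omega_{X_i}$ has positive measure. Take a set $R$ generic over $\bigcup_iX_i$ and a tuple of distinct vertices of $R$ in this intersection. Substitute this tuple into the shape, and take the special terms of the $i$th cluster from $X_i$. Any $k$ consecutive places meet at most one cluster, so we get a walk. Pin its special terms, which are now distinct. Then (G1) holds by sparseness, and (G2) holds by Proposition~\ref{generic}(b) and genericity. Every pinned edge is one of the sets $X_i$, so (G3) holds and the gadget is clear of $Z$.
\end{proof}

\subsection{Switching and Balancing Lemmas}

\begin{proof}[Proof of Lemma~\ref{switch}]
Both parts use the following construction. Let $S$ be a $(k-2)$-set of type $j-1$, and let $a,a'\in A$, $b,b'\in B$ and $y$ be such that $Sb'b$, $Sby$, $Sya$ and $Saa'$ are edges. Form three rows. In each of them put $S$, in one fixed order, on the places outside $P'\setminus P$, with $S\cap A$ on $P$. Fill the six remaining places, from left to right, with
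\[
b',b,y,a,a',a\qquad\text{or}\qquad b,b',b,y,a,a'.
\]
Both choices give a walk whose first row has pattern $P$ and whose last row has pattern $P'$, with $y$ in the middle row only. Their surpluses differ by one. Reversing the two lists gives the other direction.

(a) Let $y$ be $j$-flexible and let $R$ be generic over $\{y\}$. As layers $j\pm1$ are full, we find $S,a,b,a',b'$ in $R$. Pin $y$ and use Proposition~\ref{generic}(b).

(b) Let $x_0$ be the $j$-flexible vertex, or any vertex if there is none. Call a $(k-1)$-set \emph{normal} if each of its subsets lies in only a null family of edges of type $j$. As layer $j$ is empty, almost all $(k-1)$-sets are normal. Let $\cX$ be the family of edges $Suy$ such that $S$ has type $j-1$, the set $Su$ is normal, and $N(Sy)$ has positive measure on the side opposite to $u$.

We show that $\cX$ is abundant. Let $Z\ni x_0$ be countable. For a $(k-2)$-set $S\not\ni x_0$, divide $V\setminus Sx_0$ into
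\[
A_S=\{y:|N(Sy)\cap A|\ge|N(Sy)\cap B|\}
\]
and the remaining part $B_S$. Almost every triple $(S,a,b)$, with $S$ of type $j-1$, $a\in A$ and $b\in B$, has the following two properties.
\begin{enumerate}[(i)]
\item The sets $Sa$ and $Sb$ are normal and satisfy~\eqref{clear}. In particular, $a\in A_S$ and $b\in B_S$.
\item No vertex of $Z$ lies in $N(Sa)\cap B_S$ or in $N(Sb)\cap A_S$.
\end{enumerate}
Indeed, a vertex $z\ne x_0$ which violated (ii) for a positive measure of triples would be $j$-flexible. Fix a triple with both properties. One of $A_S,B_S$ has at most $(n-k+1)/2$ vertices; let $u\in\{a,b\}$ lie in it. The set $Su$ has at most $(n-k+1)/2-1$ neighbors in this part, and possibly the neighbor $x_0$. Since $\delta_{k-1}(\cH)>(n-k+1)/2$, it has a neighbor $y$ in the other part. Then $Suy\in\cX$. By (ii) we have $y\notin Z$, so $Suy$ is clear of $Z$ by (i).

Now let $X=Suy\in\cX$ and let $R$ be generic over $X$. By normality, $Su\cup R$ contains no edge of type $j$. Every $k$-set $e\subset Su\cup R$ of type $j+1$ is an edge. Indeed, it has a vertex $z\in A\cap R$, and $e-z$ has no neighbor in $B\cap R$, so $z$ is a neighbor of $e-z$. Symmetrically, every $k$-set of type $j-1$ in $Su\cup R$ is an edge.

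Let $\{a,b\}$ consist of $u$ and a neighbor of $Sy$ in $R$ on the opposite side, and choose new vertices $a',b'\in R$. To the walks constructed above add, at each end, a row of new vertices of $R$ with the pattern of that end. By the previous paragraph these are still walks, and one of them has the prescribed direction and parity. Lemma~\ref{copy} completes the proof.
\end{proof}

For the Balancing Lemma we need a criterion for flexibility.

\begin{claim}\label{flex}
If in the link of $x$ both the sets of type $j-1$ and the sets of type $j$ have positive measure, then $x$ is $j$-flexible.
\end{claim}

\begin{proof}
Let $R$ be generic over $\{x\}$. Call a $(k-2)$-set $S\subset R$ of type $j-1$ an \emph{$A$-set} if $Sx$ has a neighbor in $A\cap R$, and define \emph{$B$-sets} likewise. By assumption there are an $A$-set $S_1$ and a $B$-set $S_2$. Suppose that $x$ is not $j$-flexible, so that no set is of both kinds. If $S$ is an $A$-set, then $Sxa\in\cH$ for all $a\in(A\cap R)\setminus S$. This edge shows that $(S-a')a$ is an $A$-set for every $a'\in S\cap A$. So an $A$-set remains one when its vertices in $A$ are replaced by others, and symmetrically for $B$-sets. Then $(S_2\cap A)\cup(S_1\cap B)$ is of both kinds, a contradiction.
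\end{proof}

\begin{proof}[Proof of Lemma~\ref{balance}]
Call the edges of types $h\pm1$ \emph{rare}. We first show that they form an abundant family. Suppose that none is clear of a countable set $Z$. Choose $(k-1)$-sets $T$ and $T'$, of types $h-2$ and $h+1$, which satisfy~\eqref{clear}. We may also require that neither lies in the link of a vertex $z\in Z$, unless the sets of its type have positive measure in that link. The set $T$ has $h+1$ vertices in $B$, and $T'$ has $h+1$ vertices in $A$. Hence
\[
|N(T)\cap A|+|N(T')\cap B|\ge(n-k+2)-(|B|-h-1)-(|A|-h-1)=4.
\]
If $z\in N(T)\cap A$, then $Tz$ is rare, so $z\in Z$. Thus the link of $z$ has a positive measure of sets of type $h-2$, and by~\eqref{every} also of type $h-1$. By Claim~\ref{flex}, $z$ is $(h-1)$-flexible. In the same way, every $z\in N(T')\cap B$ is $(h+1)$-flexible. This gives four flexible vertices, contrary to the assumption.

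Call a set \emph{irregular} if it is a rare edge or lies in a positive measure of rare edges. Every rare edge contains a minimal irregular set, so the minimal irregular sets form an abundant family as well. Let $X$ be one of them, and let $R$ be generic over $X$. Then $X\ne\emptyset$, the $k$-graph $\cH[X\cup R]$ has a rare edge, and all its rare edges contain $X$.

Let $\cC$ be the component of $\cH[X\cup R]$ containing the $k$-subsets of $R$ of type $h$. We claim that
\begin{equation}\label{inC}
\text{every $(k-1)$-set $U\subset X\cup R$ of type $h-1$ or $h$ with $U\not\supset X$ lies in }\cC.
\end{equation}
This is clear if $U\subset R$. Otherwise extend $U$ to an edge by a vertex of $R$. This edge is not rare, so it has type $h$. Delete from it a vertex of $X$ and use induction on $|U\cap X|$.

Next we find in $\cC$ an edge whose type is not $h$. Let $e$ be a rare edge of $\cH[X\cup R]$; by symmetry assume that it has type $h-1$. If there is $x\in X\cap B$, then $e-x\in\cC$ by~\eqref{inC}, and $e$ will do. So let $X\subset A$ and $x\in X$. Write $e=Sbb'$ with $b,b'\in B\cap R$, and take $a\in(A\cap R)\setminus e$. Every edge $Say$ with $y\in R$ lies in $\cC$, by~\eqref{inC} applied to $Say-x$. If some such $y$ lies in $A$, we have an edge of type $h+1$. Otherwise $b$ is a neighbor of $Sa$. Then $Sab\in\cC$, and hence $e\in\cC$.

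Start with an ordered edge in $R$ with pattern $P$, follow a chain to the edge just found, and return along the same chain. Repeating that edge once more changes the surplus, so we can make the surplus non-zero. Now apply Lemma~\ref{copy}.
\end{proof}

\subsection{Building the route}

\begin{proof}[Proof of Lemma~\ref{route}]
Choose a pattern $P^-\subset P_0\cap P_1$ of size $h-2$. A \emph{descent} from $P_0$ to $P_1$ consists of an $(h-1)$-switch from $P_0$ to $P^-$, some plain rows, and a compatible $(h-1)$-switch from $P^-$ to $P_1$. Fix the first switch and two versions of the second, one of each parity. By Lemma~\ref{switch}, they can be built on any two $(h-1)$-flexible vertices. If there are no two such vertices, they can be chosen clear of any finite set. Each plain row of pattern $P^-$ has surplus $-2$. So for some finite $C$, these three switches give a descent of any surplus $w'\le-C$, with $|w'|/2+O(1)$ rows.

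If $w$ is negative and infinite, one descent suffices. Its number of letters is $(h-k/2)n/2+o(n)\le n/2+o(n)$. In all remaining cases $h=k/2$ and $w=o(n)$, and the routes below have $o(n)$ letters.

Suppose that layer $h+1$ is not empty. In a generic set take an edge $e$ of type $h+1$, ordered with a pattern containing $P_0$. Replace one of its vertices to get an edge $e'$ with pattern $P_0$. The walk $e'ee'$ gives a gadget from $P_0$ to $P_0$ with surplus $1$ and no pins. Use $|w|+C$ copies of it, followed by a descent.

So let layer $h+1$ be empty. Using $(h+1)$-switches and a pattern $P^+\supset P_0\cup P_1$ of size $h+2$, we define \emph{ascents}, from $P_0$ to $P_1$ or from $P_0$ to $P_0$, in the same way. They attain every sufficiently large surplus. If the switches for an ascent from $P_0$ to $P_0$ can be chosen compatible with those for a descent from $P_0$ to $P_1$, then the two together attain the surplus $w$.

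Such a choice exists if, for one of the two values $j=h\pm1$, at most one vertex is $j$-flexible: we choose the $j$-switches last, clear of the vertices already pinned. It also exists if each value of $j$ has at least two flexible vertices and there are at least four in all, as we can then pick two disjoint pairs.

In the remaining case each value of $j$ has two flexible vertices, and Lemma~\ref{balance} applies. Build the switches for descents and for ascents from $P_0$ to $P_1$ on flexible vertices. Let $C$ be a finite number such that every surplus of absolute value at least $C$ is attained by a descent or an ascent. If $|w|\ge C$, we are done. Otherwise take $2C$ gadgets from $P_0$ to $P_0$ with surplus $w_0\ne0$, each clear of the flexible vertices and of the vertices pinned by the earlier ones. Since $|w-2Cw_0|\ge C$, one descent or one ascent completes the route.
\end{proof}

\section{Concluding remarks}

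\paragraph{The local condition:} The bound on $\Delta_{k-1}(\cH_i)$ cannot in general be dropped from the rainbow statement. Let $k=3$ and $V=\{x\}\cup A\cup B$ with $|A|=|B|=(n-1)/2$. Take all triples inside $A\cup B$, each with its own color, and all triples $xab$ with $a\in A$ and $b\in B$, colored by $a$. The minimum codegree is $(n-1)/2$, and each color is used fewer than $n/2$ times. On a tight Hamilton cycle, one of the two vertices next to $x$ lies in $A$, and the two edges containing it and $x$ have the same color.

\paragraph{The constant $c$:} It would be interesting to find an explicit value of $c$ in Theorem~\ref{main}, and to determine how the best value depends on $k$.

\paragraph{Other cycles and degrees:} The question about $\gamma=0$ in~\cite{akr} also concerns the two theorems on looser cycles proved there, which we have not addressed. Proposition~\ref{order} makes no use of the degrees of $\cH$, so it may help with these problems and with conditions on degrees of smaller sets.

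\end{document}
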